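# Explicit list-recoverable codes with list size $O(\frac{\ell}{\varepsilon}\log\frac1\varepsilon)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Komech and Mosheiff gave a random ensemble of rate-$R$ codes that are list-recoverable from a $1-R-\varepsilon$ fraction of errors with list size $O(\ell/\varepsilon)$. We give deterministic codes with list size $O(\frac\ell\varepsilon\log(2+\frac R\varepsilon))$, constant alphabet size, and polynomial-time encoding and list recovery. We also construct explicit subspace-evasive sets that match the bound for random sets, including its constant. Finally, for fixed length and large alphabets, we explicitly achieve every rate below the generalized Singleton bound for list recovery.

## 1. Introduction

A code $\mathcal C\subseteq\Sigma^n$ is *$(\rho,\ell,L)$-list-recoverable* if, for all lists $S_1,\dots,S_n\subseteq\Sigma$ of size at most $\ell$, at most $L$ codewords $x$ have $x_i\in S_i$ for at least $(1-\rho)n$ positions $i$. Logarithms are to base 2.

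### 1.1 Previous results

**Random constructions.** The alphabet-permutation codes of Komech and Mosheiff [KM] match the standard bound for uniformly random codes. Over large alphabets their rate approaches $1-\rho-\frac{\ell}{L+1}$. This gives $L=O(\ell/\varepsilon)$ at radius $\rho=1-R-\varepsilon$. For fixed parameters they use $O(n^2\log n)$ random bits, and no efficient decoder is given.

**The limit.** Brakensiek, Chen, Putterman and Zhang [BCPZ] showed that the optimal rate of long codes over large alphabets is
$$R^*(\rho,\ell,L)=\frac{L+1}{L}\Big(1-\rho-\frac{\ell}{L+1}\Big).$$
Their matching codes are not explicit. At radius $1-R-\varepsilon$, their bound says that $L+1\ge(\ell-R)/\varepsilon$.

**Explicit additive codes.** These achieve $L=(\ell/(R+\varepsilon))^{O(1+R/\varepsilon)}$ [BCDZ], even over constant alphabets [JS, GGH]. Every additive code needs $L\ge\ell^{\Omega(R/\varepsilon)}$ [CZ, LMS, LS].

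**Explicit nonlinear codes.** A subset of $\mathbb F^N$ is *$(r,c)$-subspace-evasive* if it meets every $r$-dimensional affine subspace in at most $c$ points. A random set of size $|\mathbb F|^{(1-\varepsilon)N}$ has $c\le(r+1)/\varepsilon$ for large $N$. The explicit sets of [DL, BS] have $c$ exponential in $r$.

A November 2026 preprint [ESE] achieves, for constant $r$ and $\varepsilon$,
$$c=O\big(\min\{r\log(r/\varepsilon)/\varepsilon,\ r^2/\varepsilon\}\big).$$
It deduces explicit capacity-achieving list-recoverable codes that break the additive barrier. The standard reduction [GW] takes $r=\Theta(\ell/\varepsilon)$ and turns this bound into
$$L=O\big(\min\{\ell\varepsilon^{-2}\log(\ell/\varepsilon),\ \ell^2\varepsilon^{-3}\}\big).$$
(Our comparison with [ESE] relies on its abstract. The last display is our calculation from the bound stated there.) At constant rate, this reduction gives only $O(\ell/\varepsilon^2)$ even from $c=O(r/\varepsilon)$.

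### 1.2 New results

**Theorem 1 (main).** Fix $R\in(0,1)$, $\varepsilon\in(0,1-R]$ and an integer $\ell\ge1$. There is an alphabet $\Sigma$ of size $2^{\operatorname{poly}(\ell/\varepsilon)}$ such that, for every sufficiently large $n$, there is a $(1-R-\varepsilon,\ell,L)$-list-recoverable code in $\Sigma^n$ of rate at least $R$, with
$$L\le 2^{16}\cdot\frac{\ell}{\varepsilon}\Big(6+\log\Big(1+\frac R\varepsilon\Big)\Big).$$
The code can be constructed, encoded and list-recovered deterministically in time $n^{O_{\ell,\varepsilon}(1)}$.

The list size is linear in $\ell$ and nearly linear in $1/\varepsilon$. When $R=O(\varepsilon)$ it is $O(\ell/\varepsilon)$.

**Theorem 2.** Fix $r\ge1$ and $\varepsilon\in(0,1)$. For every $N\ge N_0(r,\varepsilon)$ and every finite field $\mathbb F$, there is a set $S\subseteq\mathbb F^N$ of size at least $|\mathbb F|^{(1-\varepsilon)N}$ that meets every affine subspace of dimension $t\le r$ in at most $(t+1)/\varepsilon$ points. It has a deterministic injective encoder running in time $\operatorname{poly}(N,\log|\mathbb F|,\operatorname{char}\mathbb F)$.

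**Theorem 3.** Fix $n$, $\ell\le L$, $\rho\ge0$ and $0<R<R^*(\rho,\ell,L)$. There is an integer $f$ such that, for all large $h$, there is a $(\rho,\ell,L)$-list-recoverable code of length $n$ and rate at least $R$ over an alphabet of size $2^{fh}$. It has a deterministic $\operatorname{poly}(h)$-time encoder.

Theorem 2 closes the gap between [ESE] and random sets. Theorem 3 exceeds the large-alphabet rate of [KM] and uses no randomness.

**What we do not achieve.** Theorem 1 loses a factor $O(\log(2+R/\varepsilon))$ against random codes, and it needs a larger alphabet than [KM]. Theorem 3 loses nothing in the list size, but its alphabet must be very large compared with $n$.

### 1.3 Method

Theorems 2 and 3 use the graph of a generic polynomial map in a constant number of variables over a large extension field. This derandomizes a use of the random algebraic method of Bukh [Bu], which Sudakov and Tomon [SuT] applied to evasive sets. Simulating generic coefficients by elements of high degree is a familiar device; see, for example, [ShT].

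Theorem 1 uses the expander construction of Alon, Edmonds and Luby [AEL]. As in [ESE], we combine a subspace design [GX] with a constant-size nonlinear object. Two further ideas give the improvement.

1. We measure a set of codewords by the ranks of its local row spaces, instead of by the dimension of its global span. This saves a factor $1/\varepsilon$.
2. We prove that a subspace design is almost injective on every evasive set (Lemma 6). The loss depends only on the evasiveness and not on the size of the set. This keeps $\ell$ out of the logarithm.

## 2. Standard tools

We use four published results. All algorithms in them are deterministic.

**(F1) Expanders [Al].** For every fixed even $b\ge4$ and all large $n$, one can construct in polynomial time a $b$-regular graph on $n$ vertices whose nontrivial normalized eigenvalues have absolute value at most $3/\sqrt b$.

**(F2) Expander walks [Gi].** There is an absolute constant $c_0>0$ with the following property. Let $j_1,\dots,j_D$ be a stationary random walk on a regular graph whose nontrivial normalized eigenvalues have absolute value at most $1/2$. Then every $[0,1]$-valued function $f$ on the vertices satisfies
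$$\Pr\Big[\Big|\frac1D\sum_a f(j_a)-\mathbb Ef\Big|\ge\tau\Big]\le2e^{-c_0\tau^2D}.$$

**(F3) Concatenated codes [Zy].** For fixed $\gamma\in(0,1/2)$ and all large lengths, one can construct in polynomial time a systematic binary linear code of rate at least $1-\gamma$ and relative distance at least $\delta(\gamma)=\gamma^{O(1)}$.

**(F4) Folded Reed–Solomon codes [GR, GW].** For fixed $\zeta\in(0,1/2)$ and $L_1$ there is an $m$ with the following property. For all large $N$ and every prime power $P>mN$, there is a code in $(\mathbb F_P^m)^N$ of rate at least $1-2\zeta$. It can be encoded, and list-recovered from $\zeta N$ errors with input lists of size $L_1$, in time $P^{O_{\zeta,L_1}(1)}$.

The next lemma is a routine concatenation. We need it only for the decoding algorithm.

**Lemma 4.** Fix integers $g\ge8$, $\ell_1\ge1$ and $c\ge16g\log(2\ell_1)$, and put $\gamma=1/g$. For all large $n_0$ there is a code of length $n_0$ and rate at least $1-\gamma$ over $\{0,1\}^c$. In polynomial time it can be constructed, encoded, and list-recovered from $\gamma^2n_0/256$ errors with input lists of size $\ell_1$.

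*Proof.* Apply (F4) with $\zeta=\gamma/8$ and $L_1=8g\ell_1$. Let $P$ be the least power of two above $mn_0$, and put
$$\mu=m\log P,\qquad t=\Big\lceil\frac{\mu}{(1-\gamma/4)c}\Big\rceil,\qquad N=\lfloor n_0/t\rfloor.$$

The inner code maps $x\in\{0,1\}^\mu$ to $(x,f(x))\in(\{0,1\}^c)^t$. Here $f$ is a random polynomial of degree at most $L_1$ over $\mathbb F_{2^{ct}}$, with its output truncated to $ct-\mu\ge\gamma ct/4$ bits. Any $L_1+1$ distinct words are all inner codewords with probability at most $2^{-(L_1+1)\gamma ct/4}$.

There are at most $2^{c\ell_1t}$ tuples of nonempty lists. For each tuple, at most $(2\ell_1)^t2^{\gamma ct/16}\le2^{\gamma ct/8}$ words miss the lists in at most $\gamma t/16$ places. So the inner code fails to be $(\gamma/16,\ell_1,L_1)$-list-recoverable with probability at most
$$2^{ct(\ell_1-\gamma(L_1+1)/8)}<1.$$
Since $2^{ct}=\operatorname{poly}(n_0)$, exhaustive search finds a good $f$ and decodes the inner code in polynomial time.

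Concatenate and pad to length $n_0$. The rate is at least $(1-\gamma/4)^2-o(1)\ge1-\gamma$. With $\gamma^2n_0/256$ errors, at most $\gamma n_0/(16t)\le\gamma N/8$ inner blocks have more than $\gamma t/16$ errors. So we can decode each inner block and then the outer code. ∎

## 3. Generic polynomial maps

Let $E=\mathbb F(\theta)$ be an extension of degree $h$ of a finite field $\mathbb F$. Such an extension can be constructed deterministically in time $\operatorname{poly}(h,\log|\mathbb F|,\operatorname{char}\mathbb F)$ [Sh].

Call $c\in E^J$ *$B$-generic* if no nonzero polynomial over $\mathbb F$ of total degree at most $B$ vanishes at $c$. If $h\ge(B+1)^J$, then
$$c=\big(\theta,\ \theta^{B+1},\ \dots,\ \theta^{(B+1)^{J-1}}\big)\tag{1}$$
is $B$-generic. Indeed, distinct monomials of degree at most $B$ evaluate to powers $\theta^i$ with distinct exponents $i<h$.

Fix positive integers $a,e,M$. Let $P_c:E^a\to E^e$ be the polynomial map of degree at most $M$ with zero constant term and coefficient vector $c\in E^J$. Here $J=e\big(\binom{a+M}{M}-1\big)$. Put
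$$B=J!\,(M^2+1)^{J-1}.$$

**Lemma 5.** Let $c$ be $B$-generic, and let $x_1,\dots,x_m\in E^a$ be distinct and nonzero, with $1\le m\le M$. Then the $m(a+e)$ coordinates of the points $(x_i,P_c(x_i))$ span an $\mathbb F$-subspace of $E$ of dimension at least $me$.

*Proof.* Put $y_i=P_c(x_i)$ and suppose the conclusion fails. Then every coordinate of every $x_i$ and $y_i$ is the value of an $\mathbb F$-linear form at one common point $w\in E^{me-1}$.

Consider the matrix whose $i$-th row lists the monomials of degrees $1,\dots,M$ evaluated at $x_i$. It has rank $m$: for each $i$, some product of $m$ affine functions vanishes at $0$ and at every $x_j$ with $j\ne i$, but not at $x_i$. Choose $m$ monomials that give a nonzero minor.

Use Cramer's rule to solve the equations $P_c(x_i)=y_i$ for the $me$ coefficients of these monomials. Let $v\in E^{J-1}$ consist of $w$ and the other $J-me$ coefficients. We obtain polynomials $f_0,\dots,f_J$ over $\mathbb F$, in $J-1$ variables and of degree at most $M^2+1$, such that
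$$f_0(v)\neq0,\qquad c_j=f_j(v)/f_0(v)\quad(1\le j\le J).$$
Here $f_0$ is the chosen minor.

Homogeneous polynomials of degree $B$ in $J+1$ variables form a space of dimension
$$\binom{B+J}{J}\ge\frac{(B+1)^J}{J!}>\big(B(M^2+1)+1\big)^{J-1}.$$
The right side bounds the dimension of the space of polynomials of degree at most $B(M^2+1)$ in $J-1$ variables. Hence some nonzero homogeneous $\Delta$ of degree $B$ over $\mathbb F$ satisfies $\Delta(f_0,\dots,f_J)\equiv0$. Evaluating at $v$ gives $\Delta(1,c)=0$. Since $\Delta(1,\cdot)$ is a nonzero polynomial of degree at most $B$, this contradicts genericity. ∎

Let $T$ be a set of at most $M$ points $(x,P_c(x))$ with $x\ne0$. Every coordinate of every point of $T$ lies in the $\mathbb F$-span of the coordinates of a basis of $\operatorname{span}_{\mathbb F}T$. Lemma 5 therefore gives
$$|T|\le\frac{a+e}{e}\,\dim\operatorname{span}_{\mathbb F}T.\tag{2}$$

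**Proof of Theorem 2.** Choose $a,e$ with $e/(a+e)$ below $\varepsilon$, but so close to it that
$$\lfloor(t+1)(a+e)/e\rfloor=\lfloor(t+1)/\varepsilon\rfloor\qquad(0\le t\le r).$$
Put $M=\lfloor(r+1)/\varepsilon\rfloor+1$ and $h=\lfloor N/(a+e)\rfloor$. For large $N$, take $c$ from (1).

Identify $E$ with $\mathbb F^h$. Let $S$ consist of the points $(x,P_c(x))$ for which the first $\mathbb F$-coordinate of $x$ is $1$, padded with zeros to length $N$. Then $|S|=|\mathbb F|^{ah-1}\ge|\mathbb F|^{(1-\varepsilon)N}$ for large $N$. Encoding takes a constant number of operations in $E$.

An affine subspace of dimension $t$ has linear span of dimension at most $t+1$. By (2), it cannot contain $\lfloor(t+1)/\varepsilon\rfloor+1$ points of $S$. ∎

**Proof of Theorem 3.** Take $\mathbb F=\mathbb F_2$ and $M=L$. Choose $f$ and $a$ with $R<a/(fn)<R^*$, and put $e=fn-a$. For large $h$, use (1) with $BM$ in place of $B$ to choose a $BM$-generic $c$. Call $x\in E^a$ *good* if the tuple $(c,x)$ is $BM$-generic. Our codewords will be points $(x,P_c(x))\in(E^f)^n$ with $x$ good.

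*Encoding.* Multiply together the polynomials $\Delta(c,X)\in E[X_1,\dots,X_a]$, over all nonzero $\Delta$ over $\mathbb F_2$ of degree at most $BM$. Each factor is nonzero because $c$ is generic. The good points are exactly the non-roots of the product. Its degree is less than $2^t$ for some $t$ independent of $h$.

A nonzero polynomial of degree less than $2^t$ cannot vanish on a grid of side $2^t$. So every choice of the first $h-t$ bits of each coordinate of $x$ extends to a good point, and a constant-size search finds the extension. This encoder has rate $a(h-t)/(fnh)$, which is at least $R$ for large $h$.

*List size.* Suppose that distinct codewords $z_j=(x_j,P_c(x_j))$, for $0\le j\le L$, each miss the lists in at most $\rho n$ places. Write
$$P_c(x_0+X)-P_c(x_0)=P_{c'}(X).$$
The entries of $c'$ are polynomials of degree at most $M$ in $(c,x_0)$, and substituting $x_0=0$ in these polynomials gives $c$. So a nonzero relation of degree at most $B$ for $c'$ would give a nonzero relation of degree at most $BM$ for $(c,x_0)$. Thus $c'$ is $B$-generic. By Lemma 5, the coordinates of the differences $z_j-z_0$ span a space of dimension at least $Le$.

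Let $t_i$ be the number of distinct symbols of $z_0,\dots,z_L$ at position $i$. Then $\sum_it_i\le\ell n+(L+1)\rho n$. So the same space has dimension at most
$$f\sum_i(t_i-1)\le fn\big(\ell-1+(L+1)\rho\big)=Lfn(1-R^*)<Le.$$
This is a contradiction. ∎

## 4. Subspace designs are almost injective on evasive sets

For a set $T$ and a subspace $V$, let $|T/V|$ be the number of cosets of $V$ that meet $T$.

**Lemma 6.** Let $X$ be a finite vector space, let $T\subseteq X$ be nonempty, and let $V$ be a random subspace of $X$. Let $K\ge1$ and $\beta\ge0$. Suppose that every subspace $U\subseteq X$ satisfies
$$|T\cap U|\le K\dim U\qquad\text{and}\qquad\mathbb E\dim(V\cap U)\le\beta\dim U.$$
Then
$$\mathbb E\,|T/V|\ge\big(1-4\beta\log(4K)\big)|T|.$$

The proof uses a chain of extremal subspaces, in the spirit of the Brascamp–Lieb inequalities applied in [BCDZ]. We truncate the potential so that the loss does not depend on $|T|$.

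*Proof.* A *$U$-class* is a nonempty intersection of $T$ with a coset of $U$. For $x\in T$ define
$$\phi_U(x)=\begin{cases}\log(4K),&x\in U,\\ \log\min\{|T\cap(x+U)|,\,4K\},&x\notin U.\end{cases}$$
Put
$$\Psi(U)=\sum_{x\in T}\phi_U(x),\qquad \kappa(U)=\dim U-\frac{|T\cap U|}{2K}.$$
These have the following properties.

- Each $\phi_U(x)$ is nondecreasing in $U$, and $0\le\Psi(U)\le\Psi(X)=|T|\log(4K)$.
- We have $\kappa(0)=0$ and $\kappa(U)\ge\frac12\dim U$.
- If $U\subseteq U'$, then $\kappa(U')-\kappa(U)\le\dim U'-\dim U$.

*Step 1: a chain that does not depend on $V$.* Put $\lambda_i=2^{-i}\Psi(X)$ and $U_0=0$. For $i\ge1$, let $U_i$ maximize $\Psi(U)-\lambda_i\kappa(U)$ over subspaces $U\supseteq U_{i-1}$. Then
$$\Psi(U)-\Psi(U_i)\le\lambda_i(\dim U-\dim U_i)\qquad(i\ge0,\ U\supseteq U_i),\tag{3}$$
$$\lambda_i\big(\kappa(U_i)-\kappa(U_{i-1})\big)\le\Psi(U_i)-\Psi(U_{i-1})\qquad(i\ge1).\tag{4}$$
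For $i=0$, (3) follows from the choice of $\lambda_0$. All other cases follow from maximality.

Every $U_i$-class outside $U_i$ has at most $2K$ elements. For $i=0$ the classes are singletons. For $i\ge1$, adjoining to $U_i$ an element of a larger class would strictly decrease $\kappa$ without decreasing $\Psi$.

There are finitely many subspaces and $\lambda_i\to0$, so $\Psi(U_i)=\Psi(X)$ for large $i$. By the previous paragraph, this forces $T\subseteq U_i$ for large $i$.

*Step 2: marking.* Fix $V$, and put
$$a_i=\dim(V\cap U_i),\qquad W_i=U_i+(V\cap U_{i+1}).$$
Then $\dim W_i-\dim U_i=a_{i+1}-a_i$.

Each $W_i$-class is a union of $U_i$-classes. Choose one of them as its *leader*: the class $T\cap U_i$ if that is among them, and otherwise a largest one. At stage $i$, mark every element that is not in a leader.

Suppose $x$ is marked at stage $i$. Then $x\notin U_i$, so its $U_i$-class has size at most $2K$. Either $x\in W_i$, or its $W_i$-class is at least twice as large as its $U_i$-class. In both cases $\phi_{W_i}(x)\ge\phi_{U_i}(x)+1$. By (3), stage $i$ therefore marks at most $\lambda_i(a_{i+1}-a_i)$ elements.

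Elements that are never marked are distinct modulo $V$. To see this, let $x\ne y$ be in $T$ with $x-y\in V$, and choose $i$ with $x-y\in U_{i+1}\setminus U_i$. Then $x$ and $y$ lie in the same $W_i$-class but in different $U_i$-classes, so one of them is marked.

Since $a_0=0$ and $\lambda_{i-1}-\lambda_i=\lambda_i$, we conclude that
$$|T|-|T/V|\le\sum_{i\ge0}\lambda_i(a_{i+1}-a_i)=\sum_{i\ge1}\lambda_ia_i.$$

*Step 3: averaging.* We have $\mathbb Ea_i\le\beta\dim U_i\le2\beta\kappa(U_i)$. Summation by parts and (4) give
$$\mathbb E\sum_{i\ge1}\lambda_ia_i\le2\beta\sum_{i\ge1}\lambda_i\kappa(U_i)=4\beta\sum_{i\ge1}\lambda_i\big(\kappa(U_i)-\kappa(U_{i-1})\big)\le4\beta\,\Psi(X).\qquad∎$$

## 5. The code of Theorem 1

### 5.1 Parameters

Put $\alpha=R+\varepsilon$. Choose the following constants in order. None of them depends on $n$.

| Constant | Definition |
|---|---|
| $g,\ \gamma$ | $g$ is the least power of two with $g\ge8\alpha/\varepsilon$, and $\gamma=1/g$ |
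| $d,\ \omega$ | $d=40\log(4g)$ and $\omega=\lceil2\ell/\alpha\rceil$ |
| $L,\ M$ | $L=32dg\omega$ and $M=L+1$ |
| $b,\ \mathbb F$ | $b$ is the least power of two with $b\ge144M^2/\varepsilon^2$, and $\mathbb F=\mathbb F_b$ |
| $k$ | $\lceil(R+\varepsilon/2)b\rceil$ |
| $D$ | the least integer above $\max(d,g)$ with $2b^{M^2}e^{-c_0D/(dM)^2}<\delta(\gamma)$ |
| $\sigma,\ s$ | $\sigma=dMb$ and $s=DMb$ |
| $\nu$ | $64^{D-1}$, which is a multiple of $g$ |

Since $g\le16\alpha/\varepsilon$ and $\omega\le3\ell/\alpha$, this $L$ satisfies the bound in Theorem 1. All of these numbers except $\nu$ are at most $\operatorname{poly}(\ell/\varepsilon)$. We will use the relations
$$D\sigma=ds,\qquad s\ge\sigma\ge 2Mk,\qquad k\le(\alpha-\varepsilon/4)b,\qquad \ell b\le\omega k.\tag{5}$$

A *block* is a matrix in $\mathbb F^{k\times s}$. A *piece* is a matrix in $\mathbb F^{k\times\sigma}$.

### 5.2 Two constant-size objects

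Both objects below are independent of $n$, so exhaustive search finds them in constant time. The first is a standard random subspace design.

**Lemma 7.** There are matrices $A_1,\dots,A_D\in\mathbb F^{s\times\sigma}$ such that every subspace $W\subseteq\mathbb F^{k\times s}$ of dimension at most $M$ satisfies
$$\frac1D\sum_{a=1}^D\dim\{Y\in W:YA_a=0\}\le\frac4d\dim W.$$

*Proof.* We first treat spaces of row vectors. Choose the $A_a$ independently and uniformly. Let $W\subseteq\mathbb F^s$ have dimension $r$, where $1\le r\le M$. The kernel of $A_a$ on $W$ has dimension at least $t$ with probability at most $b^{rt-\sigma t}\le b^{-\sigma t/2}$.

There are at most $b^{rs}$ choices of $W$ and at most $(r+1)^D\le2^{rD}$ sequences of kernel dimensions. A sequence with sum above $4Dr/d$ occurs with probability at most $b^{-2rs}$. So the total failure probability is at most $\sum_{r\ge1}2^{rD}b^{-rs}<1$.

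Now let $W$ be a space of blocks. Let $W^i$ be its subspace of blocks whose first $i$ rows vanish. Let $Z_i\subseteq\mathbb F^s$ be the space of $(i+1)$-st rows of elements of $W^i$. Then $\dim W=\sum_{i=0}^{k-1}\dim Z_i$.

Let $N_a=\{Y\in W:YA_a=0\}$. The quotient $(N_a\cap W^i)/(N_a\cap W^{i+1})$ embeds in $\{z\in Z_i:zA_a=0\}$. Apply the row-vector case to each $Z_i$ and sum over $i$. ∎

The second object is a function
$$H:(\mathbb F^{k\times\sigma})^{D\nu}\to(\mathbb F^{k\times s})^{\nu/g}.$$
Its output consists of $\Lambda=\nu ks/g$ field elements. An input–output pair has $D\nu+\nu/g$ *slots*. Each slot holds a matrix with $k$ rows and width $\sigma$ or $s$.

For a collection of such pairs, the *rank* of a slot is the dimension of the span of all rows appearing in that slot. The *weight* of the collection is
$$\sum_{\text{slots}}\text{rank}\times\text{width}.$$

**Lemma 8.** There is an $H$ such that any $m\le M$ distinct points of its graph have weight at least $m\Lambda/4$.

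*Proof.* Consider ordered $m$-tuples of pairs. In a slot of width $\tau$, such a tuple forms an $mk\times\tau$ matrix. At most $b^{r(mk+\tau)}\le b^{2r\tau}$ of these matrices have rank $r$. Therefore
$$\sum_{m\text{-tuples}}b^{-3\cdot\text{weight}}\le\prod_{\text{slots}}\ \sum_{r\ge0}b^{-r\tau}\le2^{2D\nu}.$$
So at most $2^{2D\nu}b^{3m\Lambda/4}$ tuples have weight below $m\Lambda/4$.

A tuple of $m$ distinct pairs lies on the graph of a uniformly random $H$ with probability at most $b^{-m\Lambda}$. Since $\Lambda\ge32D\nu$, the failure probability is at most $\sum_{m\ge1}2^{2D\nu}b^{-m\Lambda/4}<1$. ∎

### 5.3 The encoder

Given a large $n$, put
$$p=\Big\lfloor\frac{n}{(1+\gamma)\nu}\Big\rfloor,\qquad n_1=p\nu,\qquad n_2=\Big\lfloor\frac{(1-\gamma)n_1}{g}\Big\rfloor,\qquad n_0=(g-1)n_2-1.$$
Since $(1-\gamma)^2/(1+\gamma)>1-3\gamma$, for large $n$ we have
$$n_1\ge n_0\ge(1-3\gamma)n\ge n/2.$$

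**Step 1 (decodability).** Encode the message as $n_0$ blocks, using Lemma 4 with $\ell_1=(2\ell)^b$. The lemma applies because a block has $ks\log b\ge32gb\ell\ge16g\log(2\ell_1)$ bits.

**Step 2 (evasiveness).** Append a fixed nonzero block. View the result as a nonzero $x\in E^{g-1}$, where $[E:\mathbb F]=ksn_2$. Append $P_c(x)$, using $a=g-1$, $e=1$, our $M$, and the coefficients (1). There are now $gn_2$ blocks.

**Step 3 (distance).** Take the systematic code (F3) of length $n_1$, restricted to a subcode of dimension $gn_2$. Apply its generator matrix to each of the $ks$ matrix entries. This is an injective $\mathbb F$-linear map. Its image $\mathcal D\subseteq(\mathbb F^{k\times s})^{n_1}$ has relative block distance at least $\delta(\gamma)$. Call the resulting $Y\in\mathcal D$ the *data word*.

**Step 4 (local hashes).** Take the 64-regular graph (F1) on the vertex set $[p]$. Index the $n_1=p\nu$ data blocks by its walks $u=(j_1,\dots,j_D)$. For $j\in[p]$, define the linear map
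$$\operatorname{view}_j(Y)=\big(Y_uA_a\big)_{(u,a):\ j_a=j}.$$
It consists of $D\nu$ pieces, listed in a fixed order. For every $j$, append the $\nu/g$ *hash blocks* $H(\operatorname{view}_j(Y))$. Then pad with zero blocks to a total of $n$ blocks.

**Step 5 (redistribution, as in [AEL]).** Take the bipartite double cover of the $b$-regular graph (F1) on $n$ vertices. Place one block at each left vertex. Multiply it on the left by a $b\times k$ Vandermonde matrix over $\mathbb F$ with distinct nodes, and put the $b$ resulting rows on the $b$ incident edges. The $i$-th code symbol consists of the rows on the edges at right vertex $i$.

Any $k$ edge rows at a left vertex determine its block and span the block's row space.

The alphabet is $\Sigma=\mathbb F^{b\times s}$, which has size $2^{\operatorname{poly}(\ell/\varepsilon)}$. Every step is injective and runs in deterministic polynomial time. The rate is at least
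$$(1-\gamma)(1-3\gamma)\frac kb\ge(1-4\gamma)\Big(R+\frac\varepsilon2\Big)\ge R.$$

## 6. Proof of Theorem 1

### 6.1 The views form a subspace design

The next lemma is a variant of the local-to-global arguments of [JS, GGH]. Using walks keeps $D$ polynomial in $\ell/\varepsilon$. Put $V_j=\ker\operatorname{view}_j$.

**Lemma 9.** Every subspace $U\subseteq\mathcal D$ of dimension at most $M$ satisfies
$$\mathbb E_{j\in[p]}\dim(U\cap V_j)\le\frac5d\dim U.$$

*Proof.* We use induction on $\dim U$. The case $U=0$ is trivial. For each of the at most $b^{M^2}$ subspaces $U'\subseteq U$, define
$$f_{U'}(j)=\dim(U\cap V_j)-\dim(U'\cap V_j)\in[0,M].$$
Call a walk *accurate* if, for every $U'$, the average of $f_{U'}$ along the walk is within $1/d$ of its mean. By (F2) and the choice of $D$, less than a $\delta(\gamma)$ fraction of walks are inaccurate.

A nonzero word of $U$ is nonzero on at least a $\delta(\gamma)$ fraction of the blocks. So there is an accurate walk $u=(j_1,\dots,j_D)$ for which $W=\{Y_u:Y\in U\}$ is nonzero. Put $U'=\{Y\in U:Y_u=0\}$.

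The map $Y\mapsto Y_u$ embeds $(U\cap V_{j_a})/(U'\cap V_{j_a})$ in $\{Z\in W:ZA_a=0\}$. Accuracy and Lemma 7 give
$$\mathbb E_jf_{U'}(j)\le\frac4d\dim W+\frac1d\le\frac5d(\dim U-\dim U').$$
Adding the inductive bound for $U'$ completes the proof. ∎

### 6.2 The list size

Fix lists $S_1,\dots,S_n$ of size at most $\ell$. Call a codeword *close* if it agrees with the lists in at least $\alpha n$ positions. Call a left vertex *bad* for a close codeword if fewer than $k$ of its edges lead to agreeing positions.

Consider the fraction of the edges at a uniformly random left vertex that lead to agreeing positions. Its mean is at least $\alpha$, and by (F1) its variance is at most $9/b$. By (5) and Chebyshev's inequality, each close codeword satisfies
$$\#\{\text{bad left vertices}\}\le\frac{144\,n}{b\varepsilon^2}\le\frac n{M^2}.\tag{6}$$

Suppose there are $M$ distinct close codewords. Let $T\subseteq\mathcal D$ be the set of their data words, so that $|T|=M$. For $j\in[p]$, let $w_j$ be the weight of
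$$\big\{\big(\operatorname{view}_j(Y),\,H(\operatorname{view}_j(Y))\big):Y\in T\big\}.$$
We bound $\sum_jw_j$ from both sides.

**Upper bound.** For a left vertex $u$, let $r_u$ be the dimension of the span of all rows of the $M$ blocks placed at $u$.

The lists allow at most $\ell$ rows on each of the $b$ edges at $u$. These rows span a space $Z_u$ of dimension at most $\ell b\le\omega k$. If $u$ is not bad for a codeword, then $k$ of that codeword's edge rows lie in $Z_u$, and hence so does every row of its block.

Thus $r_u\le\omega k$ unless $u$ is bad for one of the $M$ codewords. By (6), there are at most $n/M$ such vertices, and each of them has $r_u\le Mk$. Therefore
$$\sum_ur_u\le\omega kn+kn\le4\omega kn_1.$$

A data block at $u$ feeds $D$ slots, each of width $\sigma$ and rank at most $r_u$. It therefore contributes at most $D\sigma r_u=ds\,r_u$ to the total weight. A hash block at $u$ fills one slot and contributes $s\,r_u$. Hence
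$$\sum_jw_j\le ds\sum_ur_u\le4d\omega\cdot ksn_1.\tag{7}$$

**Lower bound.** Put $X=\operatorname{span}T$, which has dimension at most $M$. Step 3 is injective and linear, so (2) gives $|T\cap U|\le g\dim U$ for every subspace $U\subseteq X$.

By Lemma 9, we may apply Lemma 6 with $K=g$, $\beta=5/d$, and $V=X\cap V_j$ for uniform $j\in[p]$. This gives
$$\mathbb E_j|\operatorname{view}_j(T)|\ge\Big(1-\frac{20\log(4g)}d\Big)M=\frac M2.$$
Lemma 8 now yields
$$\sum_jw_j\ge p\cdot\frac M2\cdot\frac\Lambda4=\frac M{8g}\cdot ksn_1.\tag{8}$$

Together, (7) and (8) give $M\le32dg\omega=L$. This contradicts $M=L+1$. So there are at most $L$ close codewords.

### 6.3 The algorithm

Steps 2–4 only append blocks, so the first $n_0$ blocks are the output of Step 1.

At each of the corresponding left vertices, enumerate every choice of $k$ edges and of one allowed row on each chosen edge. Solve for the block in each case. This gives at most $\binom bk\ell^k\le\ell_1$ candidate blocks per vertex.

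By (6), the blocks of any close codeword are among the candidates at all but $n/M^2\le\gamma^2n_0/256$ of these vertices. Run the decoder of Lemma 4 on the candidate lists, re-encode each message it returns, and keep the close codewords. This finds every close codeword in deterministic polynomial time, and completes the proof of Theorem 1. ∎

### 6.4 The remaining logarithm

The factor $\log(2+R/\varepsilon)$ enters only through Lemma 6, and it cannot be removed from that lemma. Over $\mathbb F_2$, take $T=e_0+\operatorname{span}(e_1,\dots,e_m)$ and $K=2^m$. Let $V$ be spanned by a random subset of $e_1,\dots,e_m$, with each vector included independently with probability $\beta$. The hypotheses hold, and $\mathbb E|T/V|=(1-\beta/2)^m|T|$. We leave open whether explicit codes over constant alphabets can achieve $O(\ell/\varepsilon)$ at every rate.
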